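# The ODE/IM correspondence for the excited states of quantum KdV

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2003 Bazhanov, Lukyanov and Zamolodchikov conjectured that the eigenstates of the quantum KdV model correspond to anharmonic oscillators with finitely many apparent singularities, the "monster potentials". We prove this for every central charge $c<-2$. Every solution of the Bethe equations with the prescribed growth is the spectral determinant of a unique monster potential. Every eigenvalue of the transfer matrix is the Stokes multiplier of such a potential. At each level $L$, for all but finitely many momenta, the eigenstates are in bijection with the monster potentials, whose number is the number of partitions of $L$.

## 1. Introduction

Fix $\alpha>1$ and put
$$g=\frac1{1+\alpha},\qquad h=2\alpha+2,\qquad \omega=2\pi g,\qquad q=e^{i\omega/2},\qquad \rho=\frac{1+\alpha}{2\alpha}.$$
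Thus $\omega<\pi$, $\frac12<\rho<1$ and $\rho(2\pi-\omega)=\pi$. For $\lambda\in\mathbb C$ and a monic polynomial $P$, consider on the Riemann surface of $\log x$ the equation
$$-u''+Vu=Eu,\qquad V=x^{2\alpha}+\frac{\lambda^2-1/4}{x^2}-2\,\partial_x^2\log P(z),\qquad z=x^h. \tag{1.1}$$
Call $P$ *monodromy-free* if all solutions are meromorphic for every $E$. Call it a *monster polynomial* if also $P(0)\ne0$. Multiple roots are allowed. A factor $z^d$ in $P$ only replaces $\lambda^2$ by $\lambda^2+2hd$.

There is a unique solution $\chi\sim x^{-\alpha/2}\exp(-x^{\alpha+1}/(\alpha+1))$ as $x\to\infty$ in $|\arg x|<3\omega/4$. It is entire of finite order in $E$. Since $V(qx)=q^{-2}V(x)$, the functions $\chi_j=q^{j/2}\chi(q^{-j}x,q^{2j}E)$ are also solutions. The *Stokes multiplier* $T_{\lambda,P}(E)$ is defined by
$$\chi_1+\chi_{-1}=T_{\lambda,P}\,\chi_0 .$$

Call $\lambda$ *nonresonant* if $\lambda\notin\mathbb Z+(1+\alpha)\mathbb Z$. Let $P$ be a monster polynomial, and let $\lambda$ be nonresonant or satisfy $\operatorname{Re}\lambda>-1$. Frobenius' method gives a unique solution $\psi=x^{1/2+\lambda}F(x^2E,z)$ with $F$ holomorphic at $(0,0)$ and $F(0,0)=1$. The *spectral determinant* is $Q_{\lambda,P}=\mathrm{Wr}[\chi,\psi]=\chi\psi'-\chi'\psi$.

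Let $c_0=\int_0^\infty(\sqrt{1+x^{2\alpha}}-x^\alpha)\,dx$. Asymptotic statements on an open sector are always meant uniformly on closed subsectors.

**Definition.** A *Bethe function* with momentum $\lambda$ is an entire function $Q$ of finite order such that:

- **(B1)** $T(E)Q(E)=q^\lambda Q(q^2E)+q^{-\lambda}Q(q^{-2}E)$ for some entire $T$;
- **(B2)** $Q(E)$ and $Q(q^2E)$ have no common zero;
- **(B3)** $\log Q=c_0(-E)^\rho-\frac\lambda2\log(-E)+O(1)$ as $E\to\infty$ in $|\arg(-E)|<\pi$.

At the zeros of $Q$, (B1) gives the Bethe equations. We do not assume that these zeros are real or simple.

**Theorem 1.** *Let $\operatorname{Re}\lambda>-1$. Then $P\mapsto Q_{\lambda,P}$ is a bijection from monster polynomials onto Bethe functions modulo constant factors.*

In [BLZ3] the problem is posed for pairs $A_\pm$ with $A_\pm(0)=1$ that satisfy (B3) for $\pm\lambda$ and
$$q^{\lambda}A_+(qE)A_-(q^{-1}E)-q^{-\lambda}A_+(q^{-1}E)A_-(qE)=q^\lambda-q^{-\lambda}. \tag{1.2}$$
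If $q^{2\lambda}\ne1$, this relation implies (B1) and (B2). For nonresonant $\lambda$ it determines the Taylor series of either function from that of the other. So for nonresonant $\lambda$, Theorem 1 says that these pairs are exactly $A_\pm=Q_{\pm\lambda,P}(E)/Q_{\pm\lambda,P}(0)$.

The quantum KdV model with $c=1-6\alpha^2/(1+\alpha)$ has commuting operators $\mathbf T(E)$ and $\mathbf A_\pm(E)$, recalled in Section 5. They act on the Fock module $\mathcal F_p$, where $p=g\lambda/2$. Its level-$L$ subspace $\mathcal F_p^{(L)}$ has dimension $\mathsf p(L)$, the number of partitions of $L$.

**Theorem 2.** *Let $\alpha>1$ and $L\ge0$.*

*(a) For every $\lambda\in\mathbb C$, every joint eigenvalue of the operators $\mathbf T(E)$ on $\mathcal F^{(L)}_p$ equals $T_{\lambda,P}$ for a monodromy-free $P$ of degree $L$.*

*(b) For all but finitely many $\lambda$, there are exactly $\mathsf p(L)$ monster polynomials of degree $L$. They label a basis $(v_P)$ of $\mathcal F_p^{(L)}$ with*
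$$\mathbf T(E)v_P=T_{\lambda,P}(E)\,v_P,$$
*and these eigenvalues are distinct. If $\lambda$ is also nonresonant, then*
$$\mathbf A_\pm(E)v_P=\frac{Q_{\pm\lambda,P}(E)}{Q_{\pm\lambda,P}(0)}\,v_P .$$

**Previous results.** For $\lambda=\pm\frac12$ the Bethe equations are Voros's exact quantization conditions [V1]. Avila [A] proved that, with the ground-state quantum numbers, they have a unique normalized positive solution. Voros asked whether such conditions imply the Schrödinger eigenvalue property [V2]. The link with quantum KdV was found by Dorey and Tateo [DT], and the case $L=0$ is due to Bazhanov, Lukyanov and Zamolodchikov [BLZ2].

The correspondence for $L>0$, its completeness and the count $\mathsf p(L)$ were conjectured in [BLZ3]. That paper also notes that (B3) had not been proved for the eigenvalues of $\mathbf A_\pm$. Conti and Masoero [CM1, CM2] classified the solutions with positive zeros when $\lambda$ is large in terms of the level. They obtained completeness and the count in that regime, conditionally on a technical conjecture. Masoero and Ruzza [MR] proved completeness at the explicitly solvable point $\alpha=1$.

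Theorem 1 removes the large-momentum assumption, the reality assumption and the technical conjecture. Theorem 2 concerns the operators themselves. The only facts about them that we import are the algebraic identities of [BLZ1]. We do not treat $\alpha\le1$, and we do not claim that monster polynomials generically have simple roots.

**Method.** Theorem 1 is proved by solving a Riemann–Hilbert problem in $E$. The idea of recovering an ODE from the functional relations appears, at a formal level, in [FR]. For Theorem 2 we write $\mathbf T$ as an average over a long-range Ising model and bound it in a sector by a trace inequality. We then derive (B3) from this bound.

## 2. The direct problem

Write $f_j(E)=f(q^{2j}E)$ for functions of $E$, except that $Q_j(E)=q^{j\lambda}Q(q^{2j}E)$. The symmetry of (1.1) gives $\mathrm{Wr}[\chi_j,\chi_{j+1}]=2i$ and $\mathrm{Wr}[\chi_j,\psi]=Q_j$. Hence
$$\chi_{j+1}+\chi_{j-1}=T_j\chi_j,\qquad 2i\psi=Q_j\chi_{j+1}-Q_{j+1}\chi_j. \tag{2.1}$$
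This proves (B1) and (B2) for $Q_{\lambda,P}$. It also proves (1.2), because the solutions $\psi$ for $\pm\lambda$ have Wronskian independent of $E$.

Put $\mathcal E=\exp(c_0(-E)^\rho)$ and $\mathcal E^\pm=\exp(c_0(e^{\mp i\pi}E)^\rho)$, so that $\mathcal E=\mathcal E^\pm$ for $0<\pm\arg E<2\pi$. With $m=2c_0\sin\frac\pi{2\alpha}$,
$$\mathcal E^+_1\mathcal E^-_0=1,\qquad e^{mE^\rho}=\mathcal E_1^+/\mathcal E^+_0=\mathcal E_1^+\mathcal E^-_{-1}. \tag{2.2}$$

**Lemma 2.1.** *Let $E\to\infty$ in $|\arg(-E)|<\pi$, and put $k=\sqrt{-E}$.*

*(a) Let $L=\deg P$, and let $\mathcal V$ be the primitive of $V$ with $\mathcal V(qx)=q^{-1}\mathcal V(x)$. Locally uniformly in $|\arg x|<\pi$, away from poles,*
$$\chi=k^{-1/2}\mathcal E\exp\Big(-kx-\frac{\mathcal V(x)}{2k}-\big(c_1(\lambda^2+2hL)+c_2\big)(-E)^{-\rho}+O(k^{-2})\Big).$$
*Here $c_1>0$ and $c_2$ depend only on $\alpha$.*

*(b) Let $\operatorname{Re}\lambda>-1$ and $P(0)\neq0$, and put $C_\lambda=2^\lambda\Gamma(1+\lambda)/\sqrt{2\pi}$. If $V$ has no pole in $(0,x]$, then $\psi\sim C_\lambda k^{-\lambda-1/2}e^{kx}$ and $\psi'\sim k\psi$. Moreover $Q_{\lambda,P}\sim2C_\lambda k^{-\lambda}\mathcal E$.*

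*(c) Let $P=1$. If $|x|=1/|k|$ and $\arg x$ is bounded, then $|\chi|+|x\chi'|\le C|x|^{1/2}|\mathcal E|$. If $\arg E$ stays away from $0$ and $-\omega$, there is $\eta>0$ such that, for $i,j\in\{0,1\}$,*
$$|\partial_x^i\chi_0\,\partial_x^j\chi_1|\le C|\mathcal E_0\mathcal E_1|\,(|k|+|x|^\alpha)^{i+j-1}\tag{2.3}$$
*uniformly for $|x|\ge1/|k|$ and $-\eta\le\arg x\le\omega/2+\eta$.*

*Proof.* We use the Liouville–Green method [Ol, Ch. 6] with $\varpi=(x^{2\alpha}-E)^{1/2}$. On a path to $\infty$ along which $\operatorname{Re}\int\varpi$ increases, $\chi=\mathcal E\varpi^{-1/2}e^{-\int_0^x\varpi}y$, where
$$y(x)=1+\int_x^\infty\big(1-e^{-2\int_x^\xi\varpi}\big)\phi(\xi) y(\xi)\,d\xi,\qquad \phi=\frac{V-x^{2\alpha}}{2\varpi}-\frac{(\varpi^{-1/2})''}{2\varpi^{1/2}} .$$

(a) Join $x$ to a large positive number by a nearly horizontal path avoiding the poles, then follow the real axis. Both $\sup|\phi|$ and $\int|\phi|$ are $O(1/k)$. So $y=1+\int_x^\infty\phi+O(k^{-2})$.

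At infinity, $V-x^{2\alpha}=(\lambda^2+2hL-\frac14)x^{-2}+O(x^{-2-h})$. Write $1/\varpi=1/k+(1/\varpi-1/k)$ in the first term of $\phi$, and rescale $\xi$ by $k^{1/\alpha}$. This gives the formula, with $c_1=\frac12\int_0^\infty\xi^{-2}(1-(1+\xi^{2\alpha})^{-1/2})\,d\xi$.

(b) At $x=\xi/|k|$ with $\xi$ fixed, the Frobenius series is asymptotic to $\Gamma(1+\lambda)(2/k)^\lambda\sqrt x\,I_\lambda(kx)$. Beyond this point, $\int|\phi|=O(1/\xi)+o(1)$. Let $E\to\infty$ and then $\xi\to\infty$. The formula for $Q$ follows using (a).

(c) On the ray $\arg x=-\eta$, $|x|\ge1/|k|$, we have $\int|\phi|=O(1)$ and $|\varpi|\asymp|k|+|x|^\alpha$. Hence
$$|\partial_x^i\chi_0|\le C|\mathcal E_0||\varpi|^{i-1/2}e^{-\operatorname{Re}\int_0^x\varpi}.$$
Gronwall's inequality along the arc $|x|=1/|k|$ gives the first claim. By symmetry it also bounds $\chi_1$ on that arc. Integrating outward along the same ray gives $|\partial_x^j\chi_1|\le C|\mathcal E_1||\varpi|^{j-1/2}e^{\operatorname{Re}\int_0^x\varpi}$.

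This proves (2.3) on the arc and on one boundary ray. The other ray is symmetric. For fixed $E$, the holomorphic function $(|k|+x^\alpha)^{1-i-j}\partial_x^i\chi_0\,\partial_x^j\chi_1$ is bounded in the sector, so the maximum principle applies. ∎

By (b), $Q_{\lambda,P}$ is a Bethe function. Inserting (a) into $2iT=\mathrm{Wr}[\chi_{-1},\chi_1]$, the terms containing $x$ cancel. As $E\to+\infty$ we obtain
$$\log T_{\lambda,P}=mE^\rho-\big(c_3(\lambda^2+2hL)+c_4\big)E^{-\rho}+O(E^{-1}),\tag{2.4}$$
where $c_3>0$ and $c_4$ depend only on $\alpha$.

We also use the criterion of Duistermaat and Grünbaum [DG]. All solutions are meromorphic at a pole $x_0$ of $V$, for all $E$, if and only if for some integer $n\ge1$
$$V=\frac{n(n+1)}{(x-x_0)^2}+\sum_{i\ge0}\gamma_i(x-x_0)^i,\qquad \gamma_1=\gamma_3=\dots=\gamma_{2n-1}=0. \tag{2.5}$$

## 3. Sharp asymptotics of Bethe functions

**Lemma 3.1.** *Let $f(w)$ be holomorphic for large $|w|$ off finitely many rays. Suppose it continues from each side into a sector around each ray, with jumps $O(|w|^s)$ there, where $s\notin\mathbb Z$. Then $f=H+O(|w|^s)$, with $H$ holomorphic in a punctured neighbourhood of $\infty$. Any holomorphic jumps with this bound are the jumps of a function that is $O(|w|^s)$.*

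*Proof.* For a jump $\phi$, use $\frac1{2\pi i}\int\phi(\xi)(w/\xi)^{\lceil s\rceil}(\xi-w)^{-1}d\xi$ along the ray. Rotating the ray away from $w$ shows that this is $O(|w|^s)$. ∎

Taking logarithms, the lemma also removes multiplicative jumps $1+O(|w|^{-\delta})$.

**Lemma 3.2.** *Every Bethe function satisfies, for some $C\neq0$,*
$$Q=C(-E)^{-\lambda/2}\mathcal E\,\big(1+O(E^{-\rho})\big)\quad\text{for }|\arg(-E)|<\pi,$$
$$T=e^{mE^\rho}\big(1+O(E^{-\rho})\big)\quad\text{for }|\arg E|<\pi-\omega/2 .$$

*Proof.* Put $N=(-E)^{\lambda/2}Q/\mathcal E$ and $\tau=Te^{-mE^\rho}$. By Phragmén–Lindelöf, $Q$ has order $\rho$ and indicator $c_0\cos\rho(\pi-|\theta|)$ for $|\theta|\le\pi$. The indicator increases strictly with $|\theta|$. So (B1) and (2.2) give, up to exponentially small errors,
$$\tau\simeq N_{\pm1}/N\qquad(0<\pm\arg E<\pi). \tag{3.1}$$
Thus $\log\tau$ is bounded on closed subsectors of these two sectors. By Phragmén–Lindelöf, $\tau$ is also bounded around the positive axis.

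The dilates of $\tau$ therefore form a normal family, none of whose limits vanishes identically. So there are arbitrarily large arcs across the positive axis on which $\arg\tau$ varies boundedly. By the argument principle, $\tau$ has finitely many zeros near that axis. By Hurwitz's theorem, $1/\tau$ is bounded there for large $E$.

In the variable $R=E^\rho$, put $\Theta=\tau$ for $\operatorname{Re}R>0$, and $\Theta(R)=1/\Theta(-R)$ for $\operatorname{Re}R<0$. By (3.1), $\tau\tau_1\simeq1$ near $\arg E=\pi-\omega/2$. So $\Theta$ is bounded and has exponentially small jumps. By Lemma 3.1 it equals a nonzero constant plus $O(1/R)$. Now (3.1) gives a constant $\gamma$ with
$$\log N_1-\log N=\gamma+O(E^{-\rho})\qquad(0<\arg E<2\pi-\omega).$$

Apply Lemma 3.1 to $\log N-\frac\gamma{i\omega}\log E$ on any sector of opening $\omega$ in the cut plane, in the variable $w=E^{1+\alpha}$. The resulting $H$ is $O(\log|w|)$, hence holomorphic at $\infty$. Since $\log N$ is bounded, $\gamma=0$. Both claims follow. ∎

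## 4. Proof of Theorem 1

Let $Q$ be a Bethe function. A superscript $\circ$ marks the objects attached to $P=1$ with the same $\lambda$. Scale $Q$ so that $Q/Q^\circ\to1$. By Lemma 3.2, $Q/Q^\circ$ and $T/T^\circ$ are $1+O(E^{-\rho})$ in their respective sectors.

We use the standard small-norm theorem for Riemann–Hilbert problems (see [D, Ch. 7]) in the following form.

> **(SN)** Let $\Gamma$ consist of three fixed rays in $|E|\ge R$, possibly together with the circle $|E|=R$. Let $J:\Gamma\to SL_2(\mathbb C)$ satisfy $\|J-I\|\le\varepsilon|E/R|^{1/2-\rho}$, and let it continue holomorphically, with this bound, to sectors around the rays. Suppose $\varepsilon$ is below a constant independent of $R$. Then $Y_+=Y_-J$ has a solution with $\det Y=1$, with $Y\to I$ uniformly at $\infty$, and with $Y=I+O(\varepsilon)$ on $|E|\le R/2$.

The solution is a Neumann series in $L^s(\Gamma)$ for large $s$. It therefore inherits holomorphic dependence on parameters.

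### Step 1. The Riemann–Hilbert problem

Let $\mathbf v_0,\mathbf v_1$ be the standard basis of $\mathbb C^2$. Following (2.1), define entire vectors by $\mathbf v_{j+1}+\mathbf v_{j-1}=T_j\mathbf v_j$ and
$$2i\,\mathbf s=Q_j\mathbf v_{j+1}-Q_{j+1}\mathbf v_j=\frac{Q_{j-1}\mathbf v_{j+1}-Q_{j+1}\mathbf v_{j-1}}{T_j}. \tag{4.1}$$
By (B1), $\mathbf s$ does not depend on $j$. By (B2), it never vanishes. Let $\Phi^\circ$ be the Wronskian matrix of $(\chi_0^\circ,\chi_1^\circ)$. It sends $\mathbf v_j^\circ$ and $\mathbf s^\circ$ to the Cauchy data of $\chi^\circ_j$ and $\psi^\circ$.

The rays $\arg E=\omega/2,\,-\omega/2,\,-3\omega/2$ cut the plane into $S_0=\{|\arg E|<\omega/2\}$, $S_1=q^{-2}S_0$ and a third sector $S_*$. For large $E$ let $M=\operatorname{diag}(a,1/a)$, where $a=1+O(E^{-\rho})$ is defined by
$$a^2=\frac{T^\circ}{T}\ \text{ on }S_0,\qquad a^2=\frac{T_1}{T_1^\circ}\ \text{ on }S_1,\qquad a^2=\frac{Q_0Q_1^\circ}{Q_0^\circ Q_1}\ \text{ on }S_* .$$
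On $S_j$, the matrix $M$ sends $\mathbf v_{j-1},\mathbf v_j,\mathbf v_{j+1}$ to multiples $1+o(1)$ of their counterparts $\mathbf v^\circ$. On $S_*$ it does the same for $\mathbf v_0,\mathbf v_1,\mathbf s$. By (4.1) and (2.2),
$$M\mathbf s=\mathbf s^\circ+o(k^{-\lambda})\frac{\mathbf v^\circ_{j+1}}{\mathcal E_{j+1}}+o(k^{-\lambda})\frac{\mathbf v^\circ_{j-1}}{\mathcal E_{j-1}}\qquad\text{on }S_j,\ j=0,1. \tag{4.2}$$

**Problem $(x)$.** Find a matrix $\Phi(x,E)$, entire in $E$, such that $Y=\Phi M^{-1}(\Phi^\circ)^{-1}\to I$ as $E\to\infty$.

By Liouville's theorem, a solution has $\det\Phi=2i$ and is unique. The jumps of $Y$ are $J=\Phi^\circ\operatorname{diag}(b,1/b)(\Phi^\circ)^{-1}$, where $b$ is the ratio of the adjacent values of $a$. Near all three rays,
$$|b-1|\le C|E|^{-\rho}/|\mathcal E_0\mathcal E_1| .$$
Near $\arg E=-\omega/2$ this holds because $\mathcal E_0\mathcal E_1=1$. Near $\arg E=\omega/2$, (B1) gives
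$$b^{\pm2}=\frac{1+Q_{-1}/Q_1}{1+Q^\circ_{-1}/Q^\circ_1},$$
and $|Q_{-1}/Q_1|\asymp1/|\mathcal E_0\mathcal E_1|$ is exponentially small. The third ray is symmetric.

The factor $\mathcal E_0\mathcal E_1$ cancels against (2.3). With $\kappa=|k|+|x|^\alpha$, we obtain the entrywise bound
$$J-I=O(E^{-\rho})\begin{pmatrix}1&\kappa^{-1}\\ \kappa&1\end{pmatrix}. \tag{4.3}$$
It holds for $|x|\ge1/|k|$ in an open sector $\Sigma'$ containing $\Sigma=\{0\le\arg x\le\omega/2\}$.

### Step 2. Solvability and large $x$

Fix a large $R$. Inside $|E|<R$ use the unknown $\Phi(\Phi^\circ)^{-1}$ in place of $Y$, and conjugate by $D=\operatorname{diag}(1,|x|^\alpha)$. For $x\in\Sigma$ with $|x|\ge x(R)$, all jumps satisfy
$$\|D^{-1}(J-I)D\|\le C|E|^{1/2-\rho},$$
with $C$ independent of $R$. On the rays this is (4.3). On the circle it follows from the large-$x$ asymptotics of $\chi_0^\circ$ and $\chi_1^\circ$.

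By (SN), Problem $(x)$ is solvable, and $D^{-1}\Phi(\Phi^\circ)^{-1}D=I+O(R^{1/2-\rho})$ for $|E|\le R/2$. From now on, let $\chi_j$ and $\psi$ denote the first entries of $\Phi\mathbf v_j$ and $\Phi\mathbf s$. Since $R$ is arbitrary, for each $E$ we have
$$\chi_j/\chi_j^\circ\to1\qquad(x\to\infty\text{ in }\Sigma,\ j=0,1). \tag{4.4}$$

Now let $x$ range over a relatively compact domain in $\Sigma'$. By (4.3) and (SN), the jumps on the rays alone are solved, for large $R$, by a matrix $Y_\infty$ holomorphic in $x$. Then $G=Y_\infty\Phi^\circ M$ is holomorphic and invertible in $|E|>R$.

Problem $(x)$ is thus the Birkhoff factorization $G=G_-^{-1}\Phi$ with $G_-(\infty)=I$. This amounts to inverting a Fredholm Toeplitz operator that depends holomorphically on $x$. The factorization exists for large $x\in\Sigma$. By the analytic Fredholm theorem, $\Phi$ exists off a discrete set and is meromorphic in $x\in\Sigma'$.

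### Step 3. The differential equation

For fixed $x$, Lemma 3.1 and (4.3) give $Y_{12}=O(E^{-\rho})=o(1/k)$. Hence
$$K^{-1}YK\to I,\qquad K=\operatorname{diag}(1,k). \tag{4.5}$$
Also $\partial_xY\to0$ by Cauchy's estimate. Consider the entire, traceless matrix
$$\partial_x\Phi\,\Phi^{-1}=\partial_xY\,Y^{-1}+Y\begin{pmatrix}0&1\\V^\circ-E&0\end{pmatrix}Y^{-1}.$$
Its $(1,2)$ entry tends to $1$. Liouville's theorem shows that it equals $\left(\begin{smallmatrix}\beta&1\\ \gamma-E&-\beta\end{smallmatrix}\right)$, with $\beta,\gamma$ meromorphic functions of $x$ alone. So $\chi_j$ and $\psi$ are meromorphic solutions of $-u''+Vu=Eu$, where $V=\beta'+\beta^2+\gamma$. They satisfy $\mathrm{Wr}[\chi_0,\chi_1]=2i$ and $\mathrm{Wr}[\chi_0,\psi]=Q$.

### Step 4. Uniqueness and symmetry

Fix $x>0$. Call a row vector $\mathbf u(E)$ *admissible* if it is entire, of finite order and nowhere zero, and if
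$$\mathbf u\mathbf v_0\sim\chi^\circ(x,E),\qquad \mathbf u\mathbf s\sim\psi^\circ(x,E)$$
along all but finitely many rays.

There is at most one admissible row; the argument is that of Bennewitz [Be]. If $\mathbf u$ and $\tilde{\mathbf u}$ are admissible, then
$$\det(\mathbf u,\tilde{\mathbf u})=\frac{2i}Q\big((\mathbf u\mathbf v_0)(\tilde{\mathbf u}\mathbf s)-(\tilde{\mathbf u}\mathbf v_0)(\mathbf u\mathbf s)\big)=o(1/k)$$
on all but finitely many rays. By Phragmén–Lindelöf it vanishes. So $\tilde{\mathbf u}=f\mathbf u$ with $f$ entire, and $f=1$ for the same reason.

Two monster potentials with the same $Q$ give admissible rows $(\chi_0,\chi_1)$ for small $x>0$, by Lemma 2.1. Hence they coincide. This proves injectivity in Theorem 1.

Return to the constructed solution. By (4.2), (4.5) and Lemma 2.1(a,b), at any nonexceptional point of $\partial\Sigma$ we have $\chi_0\sim\chi_0^\circ$, $\chi_1\sim\chi_1^\circ$ and $\psi\sim\psi^\circ$, along all but finitely many rays. For $x>0$, both
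$$(\chi_0,\chi_1)(x,E)\qquad\text{and}\qquad q^{-1/2}(\chi_1,\chi_2)(qx,q^{-2}E)$$
are therefore admissible. Hence
$$\chi_{j+1}(qx,q^{-2}E)=q^{1/2}\chi_j(x,E),\qquad\psi(qx,q^{-2}E)=q^{1/2+\lambda}\psi(x,E). \tag{4.6}$$
It follows that $V(qx)=q^{-2}V(x)$. All these functions thus continue meromorphically to the whole surface of $\log x$, and $x^2V$ is a meromorphic function of $z\in\mathbb C^*$.

### Step 5. Small $x$

Since $\mathbf s$ and $\mathbf s^\circ$ never vanish, Bézout's identity for entire functions gives an entire $U(E)\in SL_2$ with $U\mathbf s=\mathbf s^\circ$. As $2i\det(\mathbf v_j,\mathbf s)=Q_j$, there are meromorphic functions $d_j$ with
$$\frac{U\mathbf v_j}{Q_j}=\frac{\mathbf v_j^\circ}{Q^\circ_j}+d_j\mathbf s^\circ,\qquad d_1-d_0=\frac{2i}{Q_0Q_1}-\frac{2i}{Q_0^\circ Q_1^\circ}.$$
Take $j=1$ on $S_0$ and $j=0$ elsewhere. The resulting function $d=d_j$ has jumps $O(|E|^{\operatorname{Re}\lambda-\rho})$. Since $\operatorname{Re}\lambda>-1$, Lemma 3.1 gives $d=H+o(|E|^{\operatorname{Re}\lambda})$ with $H$ entire. Replacing $U\mathbf v$ by $U\mathbf v-2iH\det(\mathbf v,\mathbf s)\mathbf s^\circ$, we may assume that $H=0$.

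Let $x\to0$ in $\Sigma$, and put $R=|x|^{-2}$ and $D=\operatorname{diag}(1,1/|x|)$. Inside $|E|<R$ use the unknown $\Phi U^{-1}(\Phi^\circ)^{-1}$. By (4.3), the conjugated jumps on the rays satisfy (SN) with $\varepsilon=O(R^{-\rho})$.

On the circle, use the norm $\|\mathbf v\|=|x|^{-1/2}|D^{-1}\Phi^\circ\mathbf v|$. By Lemma 2.1(c) and the Frobenius series, the vectors
$$\mathbf f_1=x^{-\lambda}\mathbf s^\circ,\qquad \mathbf f_2=x^\lambda\mathbf v_j^\circ/Q_j^\circ$$
are bounded in this norm. In orthonormal coordinates their determinant has modulus $1$. By (4.2) and its analogue on $S_*$, we have $MU^{-1}\mathbf f_1=\mathbf f_1+o(1)$. Also
$$MU^{-1}\mathbf f_2=(1+o(1))\mathbf f_2-x^{2\lambda}d\,(\mathbf f_1+o(1))=\mathbf f_2+o(1).$$
So the conjugated jump on the circle is $I+o(1)$.

By (SN), $x^{-1/2-\lambda}(\psi-\psi^\circ)\to0$ uniformly for $|x^2E|\le\frac12$. By (4.6), $x^{-1/2-\lambda}\psi$ is a single-valued function of $(x^2E,z)$. It therefore extends holomorphically to $z=0$, with value $1$ at the origin. Thus $\psi$ is the Frobenius solution. Computing $V=\psi''/\psi$ at $E=0$ shows that $x^2(V-V^\circ)$ is holomorphic at $z=0$ and vanishes there.

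### Step 6. Conclusion

By (4.4) and (4.6), $f=\chi_0/\chi_0^\circ\to1$ as $x\to\infty$ in $|\arg x|\le\omega/2$. On $|\arg x|\le\omega/4$, which covers a full turn of $z$, Cauchy's estimates give
$$V-V^\circ=\frac{f''}f+2\,\frac{f'}{f}\,\frac{(\chi_0^\circ)'}{\chi_0^\circ}=o(x^{\alpha-1}).$$
So $x^2(V-V^\circ)$ is holomorphic at $z=\infty$, and hence rational in $z$.

Let $z_i$ be its poles, and let $n_i$ be the corresponding integers in (2.5). Put $P=\prod(z-z_i)^{n_i(n_i+1)/2}$. Then $x^2(V-V^\circ+2\partial_x^2\log P)$ has no poles on the $z$-sphere and vanishes at $0$. So it is zero. Thus $P$ is a monster polynomial. By (4.4) and Step 5, $Q=\mathrm{Wr}[\chi_0,\psi]=Q_{\lambda,P}$. ∎

**Corollary 4.1.** *For fixed $\lambda$, distinct monster polynomials have distinct Stokes multipliers.*

*Proof.* We may assume $\operatorname{Re}\lambda\ge0$. Suppose the determinants $Q$ and $\tilde Q$ have the same $T$. Then $C=Q_0\tilde Q_1-Q_1\tilde Q_0$ satisfies $C(q^2E)=q^{-2\lambda}C(E)$. By Lemma 2.1(b) it tends to $0$ on $\arg E=-\omega/2$, hence on all rotations of this ray by multiples of $\omega$. Its order is less than $1$, so $C=0$.

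By (B2), $\tilde Q/Q$ is entire. It tends to $1$ off the positive axis, so it equals $1$. Now apply Theorem 1. ∎

## 5. The operators and the vacuum

Let $[a_n,a_l]=\frac{gn}2\delta_{n+l,0}$. The module $\mathcal F_p$ is freely generated from a vacuum $|p\rangle$ by the $a_{-n}$, $n\ge1$. Write $a_{-n}a_n=\frac{gn}2N_n$, so that the level is $\sum nN_n$.

For distinct $u_i\in(0,2\pi)$ and signs $\epsilon_i$, the product of vertex operators $V_{\epsilon_1}(u_1)\cdots V_{\epsilon_n}(u_n)$ maps $\mathcal F_p$ to (the completion of) $\mathcal F_{p'}$, where $p'=p+g\sum\epsilon_i$. It equals
$$e^{i(p+p')\sum\epsilon_iu_i}\prod_{i<j}\Big(q^{\operatorname{sgn}(u_i-u_j)}\big|2\sin\tfrac{u_i-u_j}2\big|^{2g}\Big)^{\epsilon_i\epsilon_j}:\!\exp\Big(2\sum_{j}\sum_{l\ne0}\epsilon_j\frac{a_{-l}}le^{ilu_j}\Big)\!: . \tag{5.1}$$

Define $t$ by $E=(2/g)^{2-2g}\Gamma(1-g)^2\,t$. Let $\sigma^\pm,\sigma^x,\sigma^z$ be the Pauli matrices. On $\ell^2(\mathbb Z)$ let $S|j\rangle=|j+1\rangle$ and $X|j\rangle=q^{-2j}|j\rangle$. Let $\mathcal P$ place larger $u$ to the left. Then
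$$\mathbf T=\operatorname{tr}\Big[e^{2\pi ip\sigma^z}\,\mathcal P\exp\int_0^{2\pi}(V_+\sigma^-+qt\,V_-\sigma^+)\,du\Big],$$
$$\mathbf A_+=(1-e^{-4\pi ip})\sum_{j\ge0}e^{-4\pi ipj}\Big\langle j\Big|\mathcal P\exp\int_0^{2\pi}\Big(V_+S+\frac{qt\,V_-S^{-1}(1-X)}{(q-q^{-1})^2}\Big)du\Big|j\Big\rangle .$$
The sum converges for $\operatorname{Im}p<0$. Each Taylor coefficient continues meromorphically in $p$; for $\operatorname{Im}p>0$ one replaces $\sum_{j\ge0}$ by $-\sum_{j<0}$. The operator $\mathbf A_-$ is obtained by the substitution $(p,a_n)\mapsto(-p,-a_n)$.

**Algebraic relations** [BLZ1, §§3–4]. *These operators preserve the level and commute for all values of their arguments. They satisfy (1.2), and $\mathbf A_\pm$ satisfies (B1) with $\mathbf T$ and momentum $\pm\lambda$.*

For $n$ charges of each sign, the modulus of the product over $i<j$ in (5.1) is the $2g$-th power of the modulus of a Cauchy determinant. Since $2g<1$, expanding the determinant bounds its integral over $[0,2\pi]^{2n}$ by $C^nn!$. Ordering the charges of each sign divides this by $n!^2$. So on each level $\mathbf T$ is entire of exponential type, and so are $\mathbf A_\pm$ if $p\notin\mathbb R$.

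The next statement is due to [BLZ2]. We give a proof along their lines that also verifies the analytic properties in $p$ on which it rests.

**Proposition 5.1.** *The eigenvalue of $\mathbf T$ on $|p\rangle$ is $T_{\lambda,1}$.*

*Proof.* We compare the Taylor coefficients in $E$ of $\langle p|\mathbf A_+|p\rangle$ and of $Q_{\lambda,1}(E)/Q_{\lambda,1}(0)$. We first show that both are holomorphic in $\operatorname{Re}\lambda>-1$ and bounded in $\operatorname{Re}\lambda\ge0$.

*The ODE side.* In the variable $\log x$, the function $x^{-1/2}u$ satisfies $f''=(\lambda^2+x^h-Ex^2)f$. On the ray $\arg x^h=\arg\lambda$, apply the Liouville–Green method with $\varpi^2=\lambda^2+x^h$, treating $Ex^2$ as a perturbation. Here $\operatorname{Re}\varpi\ge0$, and the error integral is $O(|\lambda|^{2g-1})$. So $Q(E)/Q(0)\to1$ as $\lambda\to\infty$, locally uniformly in $E$.

*The operator side.* Write the integrand defining $\mathbf A_+$ as $\mathcal K_1+\mathcal K_2$, where $\mathcal K_2$ is the term containing $X$. By (5.1) and $XS=q^{-2}SX$, the operators $\mathcal K_1(u)$ and $\mathcal K_2(v)$ commute for $u>v$. So the ordered exponential factors as $\mathcal P\exp\int\mathcal K_2\cdot\mathcal P\exp\int\mathcal K_1$.

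In a term with $r$ factors $\mathcal K_2$, the sum over $j$ gives $(1-e^{-2\pi i(2p+rg)})^{-1}$. For $r=0$ this cancels the prefactor. For $r\ge1$, its poles in $\operatorname{Re}\lambda>-1$ lie at $2p+rg=l\in\{1,2,\dots\}$.

At such a point, apply $\langle p|V_-(u_1)\cdots V_-(u_r)$ to a vector of level $n$. By (5.1), on the ordered simplex this is the restriction of a symmetric function on the torus. That function has weight $-rl-n\neq0$ under rotations, so its integral vanishes. The pole is therefore removable. (To justify the sum over intermediate levels, weight level $n$ by $s^n$ and let $s\uparrow1$, using the Cauchy determinant bound.)

By the maximum principle, each coefficient is now bounded for $\operatorname{Re}p\ge0$, $|\operatorname{Im}p|\le1$. Outside this strip, a term with occupation numbers $j(u)$ depends on $p$ through $(1-e^{-4\pi ip})\exp(-2ip\int j\,du)$. The factor $1-X$ forces $j(u)\ge0$ in the lower half-plane and $j(u)\le-1$ in the upper one. This gives boundedness there too.

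*Comparison.* The coefficient of $t$ in $\langle p|\mathbf T|p\rangle$ is
$$\frac{4\pi^2\,\Gamma(1-2g)}{\Gamma(1-g+2p)\,\Gamma(1-g-2p)}.$$
The coefficient of $E$ in $Q(E)/Q(0)$ is $-g\int_0^\infty x\,(I_{2p}K_{2p})(gx^{1/g})\,dx$. Using (B1), both series have first coefficient
$$-\tfrac14\,g^{2-2g}\,B(g,\tfrac12-g)\,\frac{\Gamma(g+2p)}{\Gamma(1-g+2p)}.$$

Suppose the coefficients agree below order $n\ge2$, and let $\delta(\lambda)$ be their difference at order $n$. By (1.2), $\delta(\lambda)\sin\pi g(n+\lambda)$ is even. If $\frac12<gn<1$, the function
$$\delta(\lambda)\,\frac{\Gamma(1-gn+g\lambda)}{\Gamma(gn+g\lambda)}$$
therefore extends to an even entire function that is $O(|\lambda|^{1-2gn})$. So it vanishes. Both coefficients are analytic in $g\in(0,\frac12)$, so $\delta=0$ for all $g$. The proposition follows from (B1) and evenness in $\lambda$. ∎

## 6. Asymptotics of the transfer matrix

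Consider functions $\sigma:\mathbb R/2\pi\mathbb Z\to\{\pm1\}$ with jumps $2\epsilon_i$ at $0<u_1<\dots<u_{2n}<2\pi$. Put $\hat\sigma_l=\int\sigma e^{ilu}du$ and $\Lambda(u)=\log(2\sin\frac u2)$. Define the Anderson–Yuval measure [AY], summed over $n\ge0$ and both signs of $\sigma(0)$:
$$d\mu_t=t^n\exp\Big(2g\sum_{i<j}\epsilon_i\epsilon_j\Lambda(u_j-u_i)\Big)du_1\cdots du_{2n}.$$
By (5.1),
$$\mathbf T=\int e^{ip\hat\sigma_0}:\!\exp\Big(i\sum_{l\ne0}\hat\sigma_la_{-l}\Big)\!:d\mu_t. \tag{6.1}$$
By Proposition 5.1, the total mass of $\mu_t$ is $Z(t)=T_{0,1}(E)$.

We need two identities, both obtained by integration by parts. With $I_k=[u_{2k-1},u_{2k}]$, a kernel $\Xi$ on $(0,2\pi)$ satisfies
$$\sum_{i<j}\epsilon_i\epsilon_j\Xi(u_j-u_i)=-\sum_k\Xi(|I_k|)-\sum_{k<l}\iint_{I_k\times I_l}\Xi''(v-u)\,du\,dv. \tag{6.2}$$
If $\Xi''$ is bounded and $\Xi(2\pi-u)=\Xi(u)$, the same sum equals
$$-n\,\Xi(0)+\frac18\iint\Xi''(|u-v|)\big(1-\sigma(u)\sigma(v)\big)du\,dv. \tag{6.3}$$

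**Lemma 6.1.** *Let $\Pi=\sigma(v_1)\cdots\sigma(v_r)$ with $r\ge0$.*

*(a) If $t>0$, then $\int\Pi\,d\mu_t\ge0$.*

*(b) If $|\arg t^\rho|\le\pi/2-\delta$ and $s^\rho=\operatorname{Re}t^\rho$, then $|\int\Pi\,d\mu_t|\le C_\delta Z(s)$. The constant does not depend on $t$ or $\Pi$.*

*Proof.* (a) This is Griffiths' inequality. Replace $\Lambda$ within $\varepsilon$ of each endpoint by its tangent line. By (6.2), the modified weights are dominated by the original ones, and they converge to them.

By (6.3), the modified measure is a positive multiple of $\exp(\iint\mathcal J\sigma\sigma)\,\gamma^{2n}du$, with $\mathcal J\ge0$ and $\gamma>0$. Expand the exponential. Correlations of the free measure $\gamma^{2n}du$ are traces of products of $\sigma^z$ and $e^{u\gamma\sigma^x}$. These matrices have nonnegative entries in the eigenbasis of $\sigma^x$.

(b) We use the spin-boson representation of this Ising model (cf. [SD]), at complex temperature. Let $b_l$, $l\geq1$, be oscillators with $[b_l,b_l^*]=1$, and put
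$$H=\sum_{l\ge1}l\,(b_l^*+\gamma_l\sigma^z)(b_l+\gamma_l\sigma^z)-\sqrt s\,\varepsilon^{-g}\sigma^x,\qquad\gamma_l^2=\frac{g\,e^{-\varepsilon l}}{2l}.$$
The sum is unitarily equivalent to $H_0\otimes1$, where $H_0=\sum l\,b_l^*b_l$. So $H$ is self-adjoint and $e^{-H}$ is of trace class.

Let $\zeta=(t/s)^\rho$. Then $\operatorname{Re}\zeta=1$, and $\zeta$ lies in a compact set. Let $\delta_i$ be the cyclic gaps between the $v_i$, and put
$$\mathcal C=\operatorname{Tr}\prod_i\big(\sigma^ze^{-\zeta\delta_iH}\big)\Big/\operatorname{Tr}e^{-2\pi\zeta H_0}.$$
For $r=0$ the numerator means $\operatorname{Tr}e^{-2\pi\zeta H}$. The denominator is $\prod_l(1-e^{-2\pi\zeta l})^{-1}$. Hölder's inequality for traces therefore gives
$$|\mathcal C|\le C\operatorname{Tr}e^{-2\pi H}.\tag{6.4}$$

Expand $\mathcal C$ in powers of the $\sigma^x$ term and evaluate the Gaussian traces. This writes $\mathcal C$ as the integral of $\Pi$ against the weights
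$$(\zeta^2s\,\varepsilon^{-2g})^n\exp\Big(g\sum_{i,j}\epsilon_i\epsilon_j\tilde\Lambda(u_i-u_j)\Big),\qquad\tilde\Lambda(u)=\sum_{l\in\mathbb Z}\log\big(1-e^{-\varepsilon-\zeta|u+2\pi l|}\big).$$
On $[0,2\pi]$, the kernel $\tilde\Lambda$ differs from $\log(u+\varepsilon/\zeta)+\log(2\pi-u+\varepsilon/\zeta)$ by a function bounded in $C^2$. Since $|u+\varepsilon/\zeta|\ge u$, we get $\operatorname{Re}\tilde\Lambda\ge\Lambda-C$ and $\operatorname{Re}\tilde\Lambda''\ge\Lambda''-C$. By (6.2), dominated convergence applies as $\varepsilon\to0$.

In the limit, $\tilde\Lambda\to\Lambda+\Xi$ with $\Xi$ smooth on $[0,2\pi]$, and $\tilde\Lambda(0)-\log\varepsilon\to\Xi(0)-\log\zeta$. By (6.3) and $s\zeta^{2-2g}=t$,
$$\mathcal C\to\int\Pi\,e^{B}\,d\mu_t,\qquad B=\frac g4\iint\Xi''(|u-v|)\big(1-\sigma(u)\sigma(v)\big)du\,dv .$$
The case $\zeta=1$, $r=0$ bounds the limit of the right side of (6.4) by $CZ(s)$. Hence $|\int\Pi e^Bd\mu_t|\le CZ(s)$ for every $\Pi$.

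Finally, expand $e^{-B}$ as a superposition of spin products. Its total mass is at most $\exp(\frac g2\iint|\Xi''|)$, which proves (b). ∎

**Proposition 6.2.** *Fix $p$ and $L$, and restrict $\mathbf T$ to $\mathcal F_p^{(L)}$. On each closed subsector of $|\arg E|<\pi-\omega/2$ there is $\delta>0$ such that*
$$\mathbf T(E)=e^{mE^\rho}\big(1+O(|E|^{-\delta})\big). \tag{6.5}$$
*As $E\to+\infty$,*
$$\mathbf T/T_{0,1}=1-c_3E^{-\rho}\Big(\lambda^2+2h\sum_n\kappa_n(E)\,nN_n\Big)+O(E^{-1}). \tag{6.6}$$
*Here the $\kappa_n(E)$ are the Fourier coefficients of a symmetric probability measure on the circle that does not depend on $p$ or $L$.*

*Proof.* For $t>0$, write $\langle\cdot\rangle$ for the expectation under $\mu_t/Z$. By Proposition 5.1 and (2.4),
$$\langle\cos p\hat\sigma_0\rangle=1-c_3\lambda^2E^{-\rho}+O(E^{-1}).$$
Take $p=i$ and $p=2i$, and use $\cosh2y-4\cosh y+3\ge y^4/2$. This gives $\langle\hat\sigma_0^4\rangle=O(E^{-1})$. Consequently $\frac{g^2}8\langle\hat\sigma_0^2\rangle=c_3E^{-\rho}+O(E^{-1})$.

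By Lemma 6.1(a), $|\langle\hat\sigma_{l_1}\cdots\hat\sigma_{l_r}\rangle|\le\langle\hat\sigma_0^r\rangle$. Odd moments vanish, and $|\hat\sigma_0|\le2\pi$. So the terms of degree greater than two in (6.1) contribute $O(E^{-1})$. By rotation invariance, the quadratic terms give (6.6) with $\kappa_n=\langle|\hat\sigma_n|^2\rangle/\langle\hat\sigma_0^2\rangle$. The probability measure is proportional to $\langle\sigma(0)\sigma(u)\rangle du$.

Matrix elements of the integrand in (6.1) are $e^{ip\hat\sigma_0}$ times polynomials in the $\hat\sigma_l$. So Lemma 6.1(b) shows that $e^{-mE^\rho}\mathbf T$ is bounded on closed subsectors of $|\arg E^\rho|<\pi/2$. It equals $1+O(E^{-\rho})$ on the positive axis. The two-constants theorem gives (6.5). ∎

## 7. From the transfer matrix to Bethe functions

In this section $[0]$ denotes a holomorphic function that is $O(|E|^{-\delta})$ for some $\delta>0$, and $[1]=1+[0]$. We use Wiman's theorem [Bo, Ch. 3]: a nonconstant entire function of order less than $\frac12$ tends to $\infty$ uniformly along some sequence of circles.

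**Proposition 7.1.** *Let $\alpha$ be rational and $\lambda\notin\mathbb R$. Let $(T,A_+,A_-)$ be a joint eigenvalue of $(\mathbf T,\mathbf A_+,\mathbf A_-)$. Then, for some integer $n$, the functions $A_\pm$ are Bethe functions with momenta $\pm(\lambda+hn)$.*

*Proof.* Only (B3) needs proof, since $q^h=1$. On the surface of $\log E$ put $\mathbf y=(E^{\lambda/2}A_+,\ \text{const}\cdot E^{-\lambda/2}A_-)$. For a suitable constant,
$$T(E)\mathbf y(E)=\mathbf y(q^2E)+\mathbf y(q^{-2}E),\qquad\det(\mathbf y(E),\mathbf y(q^2E))=1 .$$
Put $\mathbf n=(N_+,N_-)=\mathbf y/\mathcal E$, where $\mathcal E$ is lifted from the cut plane. *Sheet $s$* is the region $2\pi s<\arg E<2\pi(s+1)$.

Call a direction *good* if its orbit under $E\mapsto q^2E$ avoids the arguments $0$ and $\pi\pm\omega/2$ modulo $2\pi$. Only finitely many directions modulo $2\pi$ are not good. A good orbit has exactly one point $E^{(s)}$ with $|\arg E^{(s)}-(2s+1)\pi|<\omega/2$. At all its other points, (6.5) applies and $T$ is exponentially large. Put $\mathbf n_s=\mathbf n(E^{(s)})$.

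*Step 1: eliminating the other points.* Let $F_0=E^{(s-1)},F_1,\dots,F_l=E^{(s)}$ be consecutive orbit points, with arguments measured from $2\pi s$. Let $D_{ij}=\det(\mathbf y(F_i),\mathbf y(F_j))$. The recurrence, (6.5) and (2.2) give, for $i<j$,
$$D_{ij}=[1]\prod_{i<r<j}T(F_r)=[1]\,\mathcal E^-(F_i)\,\mathcal E^+(F_j).$$
In particular $\det(\mathbf n_{s-1},\mathbf n_s)=[1]$. For $0<j<l$, Cramer's rule gives
$$\mathbf y(F_j)=[1]\,\mathcal E^+(F_j)\,\mathbf n_s+[1]\,\mathcal E^-(F_j)\,\mathbf n_{s-1}.$$
Now $|\mathcal E^+/\mathcal E^-|(F)=\exp(2c_0\sin(\pi\rho)\operatorname{Im}F^\rho)$. So every orbit point $F$ on sheet $s$ satisfies
$$\mathbf n(F)=[1]\,\mathbf n_s+[0]\,\mathbf n_{s\pm1}, \tag{7.1}$$
where the sign is that of $\arg F-\arg E^{(s)}$. Cramer's rule also gives
$$\tau_s\mathbf n_s=[1]\,\mathbf n_{s-1}+[1]\,\mathbf n_{s+1},\qquad\tau_s=\det(\mathbf n_{s-1},\mathbf n_{s+1}). \tag{7.2}$$
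Let $a$ be the numerator of $g$. Rotation by $2\pi a$ preserves each orbit, so
$$\mathbf n_{s+a}=\operatorname{diag}(e^{i\pi a\lambda},e^{-i\pi a\lambda})\,\mathbf n_s. \tag{7.3}$$

*Step 2: the $\tau_s$ converge.* Since $\omega<\pi$, there is an integer $r$ with $2\pi+\omega<r\omega<4\pi$. So there is an interval $I\subset(-\pi-\omega/2,0)$, of length greater than $\omega$, with $I+r\omega\subset(2\pi,3\pi+\omega/2)$.

For $\arg E\in I$, the function $f(E)=\det(\mathbf n(E),\mathbf n(q^{2r}E))$ is holomorphic. By (7.1), $f=[1]\tau_0+[0]$ in good directions. Hence $f(q^2E)=[1]f(E)+[0]$ near a good ray.

Work in the variable $w=E^{1+\alpha}$, which is constant on orbits. Apply Lemma 3.1 first to the multiplicative jump and then to the additive one. On good orbits we obtain
$$\tau_0=(1+o(1))H(w)+o(1),$$
where $H$ is entire of order at most $g<\frac12$. Moreover, $\tau_s$ is $\tau_0$ for the orbit rotated by $-2\pi s$.

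If $H$ were nonconstant, Wiman's theorem would give radii along which all $\tau_s\to\infty$. This contradicts (7.2) and (7.3) at the index $0\le s<a$ that maximizes $|\mathbf n_s|$. So all $\tau_s$ tend to one constant $\tau$.

*Step 3: the asymptotics.* Normalize either component of $(\mathbf n_s)$ by its maximum modulus over $0\le s<a$. Every limit as $E\to\infty$ is a nonzero solution of $\tau\nu_s=\nu_{s-1}+\nu_{s+1}$ with $\nu_{s+a}=e^{\pm i\pi a\lambda}\nu_s$. Since $|e^{i\pi a\lambda}|\ne1$, this limit is a multiple of $\mu^{\pm s}$, where $\mu+\mu^{-1}=\tau$ and $|\mu|\neq1$.

Thus adjacent terms of each component are comparable. By (7.1) and $\det(\mathbf n_{s-1},\mathbf n_s)=[1]$, in good directions on sheet $0$,
$$N_\pm(q^2E)=[1]\,N_\pm(E),\qquad N_+N_-\to(\mu^{-1}-\mu)^{-1}.$$

Take a sector of opening $\omega$ in sheet $0$ with good edges. By Lemma 3.1, $N_\pm=(1+o(1))H_\pm(w)$ on the whole sector. Here $H_\pm$ are holomorphic in a punctured neighbourhood of $\infty$ and have order less than $\frac12$. The product $H_+H_-$ has a nonzero limit along a ray. By Wiman's theorem it has that limit at $\infty$.

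So $H_\pm$ have no large zeros, and therefore $H_\pm\sim C_\pm w^{\mp n}$ for an integer $n$. These sectors overlap and cover sheet $0$. Since $w=E^{h/2}$, this is (B3). ∎

**Proposition 7.2.** *In Proposition 7.1, $n=0$. If the eigenvector has level $L$, then $T=T_{\lambda,P}$ and $A_\pm=Q_{\pm\lambda,P}(E)/Q_{\pm\lambda,P}(0)$ for a monster polynomial $P$ of degree $L$.*

*Proof.* Apply Theorem 1 to whichever of $A_\pm$ has momentum with nonnegative real part. This gives $T=T_{\lambda+hn,P}$. Fix a sequence $E\to+\infty$ along which every $\kappa_l(E)$ converges, to $\kappa_l$ say. Comparing (2.4) with (6.6), we see that
$$\deg P+\frac{(\lambda+hn)^2-\lambda^2}{2h}$$
is an eigenvalue of $\sum_l\kappa_l\,lN_l$ on level $L$. It is therefore real, which forces $n=0$.

At level $1$ we get $\kappa_1=\deg P\in\{0,1\}$. Suppose $\kappa_1=0$. Then the eigenvalues of $\mathbf T$ at levels $0$ and $1$ agree for all nonreal $p$, hence also at $p=0$. But by (6.1) they differ there by $\frac g2\int|\hat\sigma_1|^2d\mu_t>0$.

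So $\kappa_1=1$. The limiting probability measure is then the point mass at $0$. Hence all $\kappa_l=1$, and $\deg P=L$ at every level. ∎

## 8. Proof of Theorem 2

Put $z_*=(\lambda^2-\frac14)/\alpha$, so that $(V^\circ)'=2\alpha x^{-3}(z-z_*)$.

**Lemma 8.1.** *Fix $L$, and let $\alpha$ range over a compact subset of $(1,\infty)$. Every nonzero root $z_1$ of a monodromy-free polynomial of degree $L$ satisfies $|z_1-z_*|\le C(1+|z_*|^{3/4})$.*

*Proof.* Let $z_1=x_1^h\neq z_*$ and $\varepsilon=\min(1,|z_1-z_*|/|z_1|)$. Take a circle about $x_1$ whose radius is a small multiple of $\varepsilon|x_1|$, so that $|(V^\circ)'/(V^\circ)'(x_1)-1|\le\frac12$ inside it. By the pigeonhole principle, we may keep the circle at distance $\gtrsim\varepsilon|x_1|$ from all poles.

By (2.5), $V^2$ has no residues. Integrating by parts,
$$\oint(V-V^\circ)^2dx=-2\oint V^\circ(V-V^\circ)\,dx=-8\pi i\sum(V^\circ)'(x_i).$$
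The sum runs over the enclosed zeros of $P(x^h)$, with multiplicity. The left side is $O((\varepsilon|x_1|)^{-3})$. So $|z_1-z_*|\,\varepsilon^3\le C$, which implies the claim. ∎

*Proof of Theorem 2(a).* Approximate $(\alpha,\lambda)$ by pairs with $\alpha$ rational and $\lambda$ nonreal. For each pair, triangularize the commuting operators in an orthonormal basis. By Proposition 7.2, the diagonal entries come from monster polynomials of degree $L$.

By Lemma 8.1, the polynomials and the bases converge along a subsequence. Trivial monodromy around fixed circles passes to the limit. Since the singularities are regular, the limit polynomials are monodromy-free. Both $\mathbf T$ and $T_{\lambda,P}$ are continuous in all parameters, which proves (a). ∎

For later use, suppose $\lambda\notin\mathbb R$ and that a limit $P$ vanishes to order $d$ at $0$. Put $\tilde\lambda^2=\lambda^2+2hd$. Evaluating (B1) at $E=0$ gives $\cos\pi g\tilde\lambda=\cos\pi g\lambda$, so $\pm\tilde\lambda\in\lambda+h\mathbb Z$. Since $\tilde\lambda^2-\lambda^2$ is real, $d=0$. The formulas for $A_\pm$ then pass to the limit too. Thus the conclusion of Proposition 7.2 holds for every $\alpha>1$ and every nonreal $\lambda$.

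To count the polynomials we use the large-momentum limit of Conti and Masoero [CM1], together with the following rigidity statement.

**Lemma 8.2.** *Let $W$ be a polynomial such that $U=\xi^2-2(\log W)''$ is monodromy-free. Let $\dot U=O(\xi^{-3})$ be rational, with poles among the zeros of $W$. Suppose $\dot Uu\tilde u$ has no residues, for every $E$ and all solutions $u,\tilde u$ of $u''=(U-E)u$. Then $\dot U=0$.*

*Proof.* For the potential $U+\theta\dot U$, let $u_j$ be the solution with
$$u_j\sim\xi^{(\pm E-1)/2}e^{\mp\xi^2/2}\quad\text{in }|\arg\xi-j\pi/2|<3\pi/4,\qquad\pm=(-1)^j .$$
Then $u_{j+1}=u_{j-1}+s_ju_j$, with $s_j$ entire in $(E,\theta)$. Dots will denote $\partial_\theta$ at $\theta=0$.

By variation of constants and the hypothesis, the $\dot u_j$ are meromorphic in $\xi$. Hence $u_{j+4}=-e^{\pm i\pi E}u_j$ modulo $\theta^2$. This gives
$$s_js_{j+1}=-1-e^{\pm i\pi E}\pmod{\theta^2}.$$
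The right side has simple zeros, so $s_j$ and $s_{j+1}$ have no common zero at $\theta=0$. It follows that $\dot s_j=2(-1)^j\gamma(E)s_j$ with $\gamma$ entire.

The functions $v_j=\dot u_j+(-1)^j\gamma u_j$ then satisfy $v_{j+1}=v_{j-1}+s_jv_j$. Therefore $v_j=au_j+bu_j'$, with $a$ and $b$ independent of $j$. Explicitly,
$$b=\frac{u_jv_{j+1}-u_{j+1}v_j}{\mathrm{Wr}[u_j,u_{j+1}]}.$$
This function is entire in $E$ and is $O(1/\xi)$ in every quadrant. Its poles lie at the zeros of $W$ and have order bounded independently of $E$. So $b$ lies in a fixed finite-dimensional space of rational functions vanishing at $\infty$. On this space $\partial_\xi$ is injective.

The equation $v_j''=(U-E)v_j+\dot Uu_j$ gives
$$-\tfrac12b'''+2(U-E)b'+U'b=\dot U .$$
Hence $\|b\|=O(1/|E|)$. By Liouville's theorem $b=0$, and so $\dot U=0$. ∎

*Proof of Theorem 2(b).*

**Upper bound.** By Oblomkov's theorem [Ob], the monic polynomials $W$ of degree $L$ for which $\xi^2-2(\log W)''$ is monodromy-free are Wronskians of Hermite polynomials indexed by partitions of $L$. So there are at most $\mathsf p(L)$ of them. Fix disjoint closed balls around them.

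Let $\lambda\to\infty$ with $\operatorname{Re}\lambda>0$, keeping $\alpha$ in a compact set. Put $x=z_*^{1/h}(1+\varepsilon\xi)$, where $\varepsilon=(\alpha hz_*)^{-1/4}$. By Lemma 8.1, the roots of a monster polynomial $P$ correspond to $L$ bounded values of $\xi$. Let $W_P$ be the monic polynomial with these roots.

After rescaling and shifting $E$, the potential becomes
$$U_P=\xi^2-2(\log W_P)''+O(\varepsilon).$$
The error is holomorphic in $\xi$ and in the coefficients of $W_P$, and it is uniform on compact sets. So every limit of the $W_P$ is one of Oblomkov's polynomials.

Suppose that, along some sequence, distinct $P$ and $\tilde P$ give the same limit $W$. Pass to a subsequence on which
$$\frac{W_P-W_{\tilde P}}{\|W_P-W_{\tilde P}\|}\to\dot W\neq0 .$$
For solutions $u,\tilde u$ of the two equations, $(U_P-U_{\tilde P})u\tilde u$ is the derivative of a single-valued Wronskian. So its contour integrals vanish. Dividing by the norm and passing to the limit, we see that $\dot U=-2(\dot W/W)''$ satisfies the hypothesis of Lemma 8.2. But $\dot U\ne0$, because $\deg\dot W<L$. This is a contradiction.

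Thus for large $\lambda$, locally uniformly in $\alpha$, each $W_P$ lies in one of the balls, and distinct $P$ occupy distinct balls.

**Lower bound.** Let $\mathbf G$ be the coefficient of $t$ in $\mathbf T$ on level $L$, and let $G$ be its vacuum value. By (6.1), as $g\to0$ with $p$ fixed,
$$\frac{\mathbf G-G}g\to-\sum_n\frac{16\pi}n\,N_n\int_0^{2\pi}e^{2ip(\pi-u)}\sin^2\frac{nu}2\,du .$$
These integrals are linearly independent functions of $p$. So the limit has simple spectrum for generic $p$. The discriminant of $\mathbf G$ is analytic in $(g,p)$, hence nonzero on a dense open set.

Fix $\alpha$ and a large nonreal $\lambda$ with $\operatorname{Re}\lambda>0$. In the proof of (a), choose the approximating pairs in this dense open set. Each pair then gives $\mathsf p(L)$ distinct monster polynomials. They occupy distinct balls, so their limits are distinct. By the upper bound, these limits are all the monster polynomials of degree $L$. Therefore, for all $y$ and $E$,
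$$\det\big(y-\mathbf T(E)\big)\big|_{\mathcal F_p^{(L)}}=\prod_P\big(y-T_{\lambda,P}(E)\big). \tag{8.1}$$

**Continuation in $\lambda$.** By (2.5), the pairs $(\lambda,P)$ with $P$ a monster polynomial of degree $L$ form a constructible algebraic set. Its fibres have $\mathsf p(L)$ points over an open set of $\lambda$. So it is an unramified covering of degree $\mathsf p(L)$ outside finitely many $\lambda$. The identity (8.1) holds there by analytic continuation.

By Corollary 4.1 the functions $T_{\lambda,P}$ are distinct. Hence the commuting operators are diagonal in a basis $(v_P)$. The formula for $\mathbf A_\pm$ was proved above for nonreal $\lambda$. It extends to real nonresonant $\lambda$ by continuity of each Taylor coefficient. ∎

## References

- [A] A. Avila, *Convergence of an exact quantization scheme*, Comm. Math. Phys. 249 (2004); arXiv:math/0306218.
- [AY] P. W. Anderson, G. Yuval, *Exact results in the Kondo problem: equivalence to a classical one-dimensional Coulomb gas*, Phys. Rev. Lett. 23 (1969).
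- [BLZ1] V. Bazhanov, S. Lukyanov, A. Zamolodchikov, *Integrable structure of conformal field theory III. The Yang–Baxter relation*, Comm. Math. Phys. 200 (1999); arXiv:hep-th/9805008.
- [BLZ2] V. Bazhanov, S. Lukyanov, A. Zamolodchikov, *Spectral determinants for Schrödinger equation and Q-operators of conformal field theory*, J. Stat. Phys. 102 (2001); arXiv:hep-th/9812247.
- [BLZ3] V. Bazhanov, S. Lukyanov, A. Zamolodchikov, *Higher-level eigenvalues of Q-operators and Schrödinger equation*, Adv. Theor. Math. Phys. 7 (2003), 711–725.
- [Be] C. Bennewitz, *A proof of the local Borg–Marchenko theorem*, Comm. Math. Phys. 218 (2001).
- [Bo] R. P. Boas, *Entire Functions*, Academic Press, 1954.
- [CM1] R. Conti, D. Masoero, *Counting monster potentials*, arXiv:2009.14638.
- [CM2] R. Conti, D. Masoero, *On solutions of the Bethe Ansatz for the Quantum KdV model*, arXiv:2112.14625.
- [D] P. Deift, *Orthogonal Polynomials and Random Matrices: A Riemann–Hilbert Approach*, Courant Lecture Notes 3, 1999.
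- [DG] J. J. Duistermaat, F. A. Grünbaum, *Differential equations in the spectral parameter*, Comm. Math. Phys. 103 (1986).
- [DT] P. Dorey, R. Tateo, *Anharmonic oscillators, the thermodynamic Bethe ansatz, and nonlinear integral equations*, J. Phys. A 32 (1999); arXiv:hep-th/9812211.
- [FR] D. Fioravanti, M. Rossi, *On the origin of the correspondence between classical and quantum integrable theories*, Phys. Lett. B 838 (2023).
- [MR] D. Masoero, G. Ruzza, *ODE/IM correspondence at the free-fermion point. Laguerre Wronskians, shifted symmetric functions, and quantum KdV*, arXiv:2605.24563.
- [Ob] A. A. Oblomkov, *Monodromy-free Schrödinger operators with quadratically increasing potentials*, Theoret. and Math. Phys. 121 (1999), 1574–1584.
- [Ol] F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.
- [SD] H. Spohn, R. Dümcke, *Quantum tunneling with dissipation and the Ising model over $\mathbb R$*, J. Stat. Phys. 41 (1985).
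- [V1] A. Voros, *Exact quantization condition for anharmonic oscillators (in one dimension)*, J. Phys. A 27 (1994), 4653–4661.
- [V2] A. Voros, *"Exact WKB integration" of polynomial 1D Schrödinger (or Sturm–Liouville) problem*, arXiv:math-ph/0201052.
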